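\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\alp}{\alpha^*}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\fin}{\nolinebreak\hspace{\stretch{1}}$\lhd$}

\title{The Hilbert compression exponents of amenable groups\\ with speed exponent $\beta$ fill the interval $\big[\frac{1-\beta}{2\beta},\frac1{2\beta}\big]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Austin, Naor and Peres showed that if the random walk on an amenable group has speed exponent $\beta$, then the Hilbert compression exponent $\alpha$ of the group is at most $\frac1{2\beta}$. We determine all the relations between these two numbers. A pair $(\beta,\alpha)$ occurs for an infinite finitely generated amenable group if and only if $\frac12\le\beta\le1$ and $\frac{1-\beta}{2\beta}\le\alpha\le\frac1{2\beta}$. In particular the bound of Austin, Naor and Peres is attained at every speed exponent, and a group on which the walk has speed $n^{1/2+o(1)}$ can have any compression exponent in $[\frac12,1]$, and no other.
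\end{abstract}

\section{Introduction}

Let $G$ be an infinite group with a finite symmetric generating set $S$, and write $|g|$ for the word length. The {\bf Hilbert compression exponent} $\alp(G)$, introduced by Guentner and Kaminker~\cite{GK}, is the supremum of those $\alpha\ge0$ for which some Lipschitz map $f:G\to L_2$ satisfies $\|f(x)-f(y)\|_2\ge|x^{-1}y|^\alpha$ for all $x,y$. A {\bf step distribution} is a symmetric probability measure $\mu$ on $G$ with finite generating support. If $\{W_n\}_{n=0}^\infty$ is the corresponding random walk, started at the identity $e$, its {\bf speed exponent} is
$$
\beta(G,\mu)=\limsup_{n\to\infty}\frac{\log\E|W_n|}{\log n}.
$$
(The version with $\liminf$ is treated in Remark~\ref{rem:liminf}.)

Austin, Naor and Peres~\cite{ANP} computed $\alp(\Z\wr\Z)=\frac23$ by showing, through Markov type, that a fast random walk on an amenable group obstructs good embeddings: $\alp\le\frac1{2\beta}$. This raises the question of how much the speed says about compression. Naor and Peres~\cite{NP} proved that equality holds for the iterated wreath products of $\Z$, whose speed exponents are $1-2^{-k}$, and for $\Z\wr\Z^2$. As far as we know, equality was not known at any other speed exponent. Austin~\cite{Aus} found an amenable group with $\alp=0$, so equality can fail. Brieussel and Zheng~\cite{BZ} realized every value of each exponent separately. Their groups built from expanders lie on the curve $\alp=\frac{1-\beta}{\beta}$, and their groups built from dihedral groups lie on a curve joining $(\frac12,1)$ to $(\frac34,\frac23)$ whose interior is strictly below $\alp=\frac1{2\beta}$. In the opposite direction, Tessera~\cite{Tes} and Gournay~\cite{Gou} bounded $\alp$ from below in terms of the return probability, and Gournay's bound implies $\alp\ge\frac{1-\beta}{1+\beta}$. Here we give the complete answer.

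\begin{thm}\label{thm:main}
For every infinite finitely generated amenable group $G$ and every step distribution $\mu$, the numbers $\alpha=\alp(G)$ and $\beta=\beta(G,\mu)$ satisfy
\begin{equation}\label{eq:region}
\frac12\le\beta\le1\qquad\text{and}\qquad\frac{1-\beta}{2\beta}\le\alpha\le\frac1{2\beta}.
\end{equation}
Conversely, if $(\beta,\alpha)$ satisfies~\eqref{eq:region}, then there is a finitely generated elementary amenable group $G$ with $\alp(G)=\alpha$, on which some simple random walk satisfies $\E|W_n|=n^{\beta+o(1)}$ and every step distribution satisfies $\beta(G,\mu)\le\beta$.
\end{thm}

The bound $\beta\ge\frac12$ is a theorem of Lee and Peres~\cite{LP}, and $\alpha\le\frac1{2\beta}$ is due to~\cite{ANP,NP}. What remains is contained in three propositions. The first is a short variation on known entropy arguments. The other two carry the weight of the paper.

\begin{prop}\label{prop:ineq}
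For an amenable group $G$ and $\beta=\beta(G,\mu)$ we have $\frac{1-\beta}{2\beta}\le\alp(G)\le\frac1{2\beta}$.
\end{prop}

\begin{prop}\label{prop:U}
For every $\beta\in[\frac12,1]$ there is an elementary amenable group $U_\beta$ with $\alp(U_\beta)=\frac1{2\beta}$, on which some simple random walk satisfies $\E|W_n|=n^{\beta+o(1)}$.
\end{prop}

\begin{prop}\label{prop:L}
For every $\alpha\in[0,1]$ there is an elementary amenable group $\Delta_\alpha$ with $\alp(\Delta_\alpha)=\alpha$, such that $\beta(\Delta_\alpha,\mu)\le\max\{\frac12,\frac1{1+2\alpha}\}$ for every step distribution $\mu$.
\end{prop}

To deduce the converse part of Theorem~\ref{thm:main}, take $G=U_\beta\times\Delta_\alpha$. Its compression exponent is $\min\{\frac1{2\beta},\alpha\}=\alpha$. The speed exponent of a walk on $G$ is the larger of the exponents of its two projections. Both are at most $\beta$, by Propositions~\ref{prop:ineq} and~\ref{prop:L}, since $\alpha\ge\frac{1-\beta}{2\beta}$ means $\frac1{1+2\alpha}\le\beta$. Finally, let $S_U$ be the generating set from Proposition~\ref{prop:U}, and let $S_\Delta$ be a symmetric generating set of $\Delta_\alpha$ containing $e$. The simple random walk defined by $S_U\times S_\Delta$ projects to the walk of Proposition~\ref{prop:U}.

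For $\beta<\frac34$, the group $U_\beta$ is a relative of $\Z\wr\Z$ in which the cost of a lamp configuration is essentially its $\ell_q$ norm, $1<q\le2$, rather than its $\ell_1$ norm. One generator makes it cheap to raise all the lamps of an interval at once, and Houghton's group makes every set of lamps as good as an interval. The group $\Delta_\alpha$ contains many nested $\ell_\infty$ products. The random walk barely notices such a product, but each one costs a Hilbertian embedding a definite power.

Several ingredients are borrowed. Lamp generators placed far apart and combined in a diagonal product are the basic tool of Brieussel and Zheng~\cite{BZ}, who also used expanders as lamp groups and metric cotype as an obstruction. The new step in Section~\ref{sec:L} is to nest this operation an unbounded number of times, in the manner of groups acting on rooted trees. It rests on Lemma~\ref{lem:cotype}, a Hilbertian form of the metric cotype inequality of Mendel and Naor~\cite{MN} that can be iterated. Lemma~\ref{lem:range} abstracts the lamplighter embeddings of~\cite{Tes,NP}. Lemma~\ref{lem:sort} is known~\cite{BCMR}, and Lemma~\ref{lem:occ} is the usual local time argument (compare~\cite{Ers,AV}).

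\section{Proof of Proposition~\ref{prop:ineq}}\label{sec:ineq}

Groups act on the right, and words are read from left to right. For $p\ge2$, a {\bf $p$-length} on $G$ is a function $\ell(g)=\|vg-v\|$, where $G$ acts by affine isometries on a closed subspace of an $L_p$ space and $v$ is a point of that subspace. For $p=2$ we say {\bf Hilbert length}. We call $\ell$ {\bf normalized} if $\ell\le1$ on the generators. A $p$-length is subadditive, and a Hilbert length is a $p$-length for every $p$. If the $\ell_j$ are $p$-lengths, then so is $(\sum_j\ell_j^p)^{1/p}$, provided that it is finite on the generators. The indicator of $G\setminus\{e\}$ is a Hilbert length.

We use two known facts. First, by an averaging argument of Gromov (see~\cite[Proposition 4.4]{CTV}), for amenable $G$ the exponent $\alp(G)$ is the supremum of those $\alpha$ for which some Hilbert length satisfies $|g|^\alpha\le C(1+\ell(g))$ for all $g$. Second, by~\cite[Theorem 2.1]{NP}, every $p$-length on any group satisfies
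\begin{equation}\label{eq:NP}
\E\big[\ell(W_n)^2\big]\le C_p\,n\,\E\big[\ell(W_1)^2\big].
\end{equation}
This is stated in~\cite{NP} for simple random walk, but the proof uses only that the steps are i.i.d.\ and symmetric.

\begin{lem}\label{lem:speed}
Let $G$ be a quotient of a group $F$, and let $\ell$ be a $p$-length on $F$. Suppose that $\gamma\le2$ and that the image in $G$ of each $\omega\in F$ has word length at most $C(1+\ell(\omega))^\gamma$. Then $\beta(G,\mu)\le\gamma/2$ for every step distribution $\mu$.
\end{lem}

\begin{proof}
Lift $\mu$ to a finitely supported symmetric measure on $F$, and apply~\eqref{eq:NP} and Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ineq}]
The upper bound is trivial if $\alp(G)\le\frac12$, and otherwise it follows from Lemma~\ref{lem:speed} with $F=G$.

For the lower bound we may assume $\beta(G,\mu)<b<1$. Replacing $\mu$ by $\frac12(\mu+\delta_e)$, we have $\mu(e)>0$ and $\E|W_n|\le Cn^b$. Let $H_n$ be the entropy of $W_n$. Comparison with the probability measure proportional to $(2|S|)^{-|g|}$ gives $H_n\le C(1+\E|W_n|)$. The increments $H_{n+1}-H_n$ are non-increasing~\cite{KV}, so they are at most $Cn^{b-1}$. Put $f_n=\sqrt{\mu^{*n}}\in\ell_2(G)$. Since relative entropy dominates the squared Hellinger distance,
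$$
H_{n+1}-H_n=\sum_s\mu(s)\,D\big(\delta_s*\mu^{*n}\,\big\|\,\mu^{*(n+1)}\big)\ge\sum_s\mu(s)\,\|\delta_s*f_n-f_{n+1}\|_2^2 .
$$
(Entropy increments are used in this way in~\cite{EK,BDKY,Oza}.) As $\mu(e)>0$, the Hilbert length $\ell_n(g)=\|\delta_g*f_n-f_n\|_2$ is at most $Cn^{(b-1)/2}$ on the generators. On the other hand, if $|g|>200\,\E|W_n|$ then Markov's inequality gives $\langle\delta_g*f_n,f_n\rangle\le\frac15$, so $\ell_n(g)\ge1$. Hence
$$
\ell^2=\sum_{j\ge1}j^{-2}\,2^{j(1-b)}\,\ell_{2^j}^2
$$
defines a Hilbert length. Choosing $j$ with $2^{jb}$ equal to a small constant times $|g|$, we get $\ell(g)\ge c|g|^{(1-b)/(2b)}/\log|g|$ for large $|g|$. Now let $b\downarrow\beta(G,\mu)$.
\end{proof}

Both constructions below use the following lemma. Let $\theta:G\to Q$ be a surjective homomorphism, where $Q$ is $\Z^2$ or the infinite dihedral group $D_\infty$, with the word length induced by $\theta(S)$. The {\bf range} of a word $s_1\cdots s_n$ is $\max_j|\theta(s_1\cdots s_j)|$. Let $\rho(g)$ be the least range of a word representing $g$.

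\begin{lem}\label{lem:range}
There is a normalized Hilbert length $\psi$ on $G$ with $\psi(g)\ge c\,\frac{1+\rho(g)}{\log(2+\rho(g))}$ for all $g\ne e$.
\end{lem}

\begin{proof}
For $r\ge1$, the elements of $\ker\theta$ with $\rho\le r$ form a subgroup $K_r$. For $|u|\le r$, all words $\tau$ of range at most $r$ with $\theta(\tau)=u$ lie in one coset $y_u\in K_r\backslash G$. These cosets are distinct, and $y_us=y_{u\theta(s)}$ for $|u|<r$ and $s\in S$. Put
$$
v_r=\sum_{|u|<r}(r-|u|)\,\delta_{y_u}\in\ell_2(K_r\backslash G).
$$
Then $\|v_rs-v_r\|^2\le|B_Q(r)|\le Cr^{-2}\|v_r\|^2$, because $Q$ is doubling. If $\langle v_rg,v_r\rangle\ne0$, then $g\in\tau^{-1}K_r\tau'$ for words $\tau,\tau'$ of range at most $r$, so $\rho(g)\le2r$. Thus $\ell_r(g)=r\|v_rg-v_r\|/\|v_r\|$ is at most $C$ on $S$ and equals $\sqrt2\,r$ when $\rho(g)>2r$. Take $\psi^2$ to be a small multiple of $\mathbf 1_{G\setminus\{e\}}+\sum_{j\ge0}(j+1)^{-2}\ell_{2^j}^2$.
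\end{proof}

If a group $H$ acts on a set $X$, we write $\G\wr_XH$ for the group of pairs $(\varphi,\sigma)\in\G^X\times H$ with the product
$$
(\varphi,\sigma)(\varphi',\sigma')=\big(x\mapsto\varphi(x)\varphi'(x\sigma),\ \sigma\sigma'\big).
$$
It helps to picture a {\bf token} $x$ starting at each site $x\in X$. As a word is read, the letters from $H$ move the tokens, and a letter $\varphi\in\G^X$ applies $\varphi(y)$ to the token currently at $y$. At the end, token $x$ is at $x\sigma$ and has received $\varphi(x)$ in total. If $\G$ acts on a space $B$, then $\G\wr_XH$ acts on $B^X$ by letting each token carry a point of $B$.

\section{Proof of Proposition~\ref{prop:U}}\label{sec:U}

We first treat $\frac12\le\beta<\frac34$. Define $q\in(1,2]$ by $\beta=\frac14+\frac1{2q}$, and put
$$
T_i=\big\lceil4^{i(1-1/q)}/i\big\rceil\qquad(i\ge1).
$$
Note that $T_1=2$ and $T_{i+1}\le2T_i$. Constants in this section may depend on $q$.

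Let $X=\Z\sqcup\{1',2',\dots\}$, viewed as three stacks $\{0,-1,\dots\}$, $\{1,2,\dots\}$ and $\{1',2',\dots\}$ with tops $0$, $1$ and $1'$. Let $X_R$ consist of the top $R$ sites of each stack. The permutation $t$ moves the top token of the first stack onto the second stack, so it is the shift $x\mapsto x+1$ of $\Z$. The permutation $t'$ moves that token onto the third stack instead. They generate Houghton's group $H$, an extension of a locally finite group by $\Z^2$.

Let $\G$ be the group of maps $\xi\mapsto\pm\xi+m$ of $\R$ with $m\in\Z$. We define $U_\beta\le\G\wr_XH$ to be generated by $t$, $t'$ and three elements of $\G^X$:
\begin{itemize}
\item $u$, which applies $\xi\mapsto\xi+1$ at the site $0$;
\item $a$, which applies $\xi\mapsto-\xi$ at the site $0$;
\item $w$, which applies $\xi\mapsto T_i-\xi$ at the site $4^i$, for all $i\ge1$ simultaneously.
\end{itemize}
Since $\G^X$ is solvable, $U_\beta$ is elementary amenable. Let $\theta=(\theta_1,\theta_2):U_\beta\to\Z^2$ record the eventual shifts of the second and third stacks.

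Define $P:X\to\R$ to vanish on the first and third stacks, to equal $T_i/2$ at $4^i$, and to be linear between consecutive points of $\{0,4,4^2,\dots\}$. The generators $t'$, $a$ and $w$ fix $P$, the generator $u$ changes one coordinate by $1$, and
$$
\|Pt-P\|_q^q\le C\sum_i4^i\,(T_i/4^i)^q\le C\sum_i i^{-q}<\infty .
$$
So $\ell_q(g)=\|Pg-P\|_q$ is at most $C|g|$, and $\ell_2(g)=\|Pg-P\|_2$ is a Hilbert length. We identify a finitely supported $f:X\to\Z$ with the element that adds $f(x)$ to each token $x$. Then $\ell_2(f)=\|f\|_2$.

\begin{lem}\label{lem:sort}
For $R\ge2$, every permutation of $X_R$ has length at most $CR\log R$.
\end{lem}

\begin{proof}
Move the $3R$ tokens to the first stack. In one pass, deal them to the other two stacks according to any rule, then return the tokens from the second stack and afterwards those from the third. A pass takes $6R$ moves and preserves the order within each of the two classes. By radix sort, $\lceil\log_23R\rceil$ passes produce any order. Finally, undo the initial moves.
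\end{proof}

\begin{lem}\label{lem:transl}
If $R\ge2$ and $f:X_R\to\Z$, then $|f|\le C(\|f\|_q+R)\log R\,\log(2+\|f\|_q)$.
\end{lem}

\begin{proof}
Let $k=4^i$, and let $I$ be a set of integers in $[k,\frac32k]$. The elements
$$
w_I=\prod_{x\in I}t^{k-x}wt^{x-k},\qquad a_I=\prod_{x\in I}t^{-x}at^{x}
$$
lie in $\G^X$ and have length at most $Ck$. The only power of $4$ in $[\frac12k,\frac32k]$ is $k$, so $w_I$ applies $\xi\mapsto T_i-\xi$ to every token of $I$. The element $a_I$ changes the sign on $I$ and is trivial elsewhere. Hence $w_Ia_Iw_I^{-1}a_I^{-1}=-2T_i\mathbf 1_I$. Cutting $[1,n]$ into intervals of at most $k/2$ points and shifting them into place one after the other, we obtain
\begin{equation}\label{eq:turbo}
\big|2T_i\mathbf 1_{[1,n]}\big|\le C(n+4^i).
\end{equation}

Given $n,m\ge1$, let $i\ge1$ be minimal with $4^i\ge n$. Expand greedily $m=c_0+\sum_{j=1}^i2c_jT_j$, where $c_i\le m/T_i$, $c_j\le1$ for $1\le j<i$, and $c_0\le3$. By~\eqref{eq:turbo}, and using $u$ for the term $c_0$,
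$$
\big|m\mathbf 1_{[1,n]}\big|\le Cn\,(m/T_i+i)\le C\,i\,(mn^{1/q}+n).
$$
Any $Y\subseteq X_R$ can be moved to $[1,|Y|]$ by a permutation of $X_{3R}$. So Lemma~\ref{lem:sort} gives $|m\mathbf 1_Y|\le C(m|Y|^{1/q}+R)\log R$. Now write the positive and negative parts of $f$ in binary, as $\sum_j2^j\mathbf 1_{Y_j}$. There are at most $C\log(2+\|f\|_q)$ terms, and each satisfies $2^j|Y_j|^{1/q}\le\|f\|_q$.
\end{proof}

\begin{lem}\label{lem:Ucomp}
Let $g\in U_\beta$ and $N=2+\max\{\rho(g),\ell_2(g)\}$. Then $|g|\le CN^{2\beta}\log^3N$.
\end{lem}

\begin{proof}
Represent $g$ by a word of range at most $r=1+\rho(g)$. Let $J\subseteq[-r,r]$ be the set of $j$ such that the letter $w$ is read an odd number of times while $\theta_1=j$. Put
$$
g_1=\Big(\prod_{j\in J}t^jwt^{-j}\Big)\,t^{\theta_1(g)}t'^{\,\theta_2(g)},
$$
so that $|g_1|\le Cr$. Let $R=5r$. A token outside $X_R$ never reaches the top of its stack, along either word. If it starts at $n>R$ in the second stack, then it stays in $[n-r,n+r]$, and this interval contains at most one power $4^i$. The token is reflected an odd number of times exactly when $4^i-n\in J$. Thus $g$ and $g_1$ act identically on the tokens outside $X_R$.

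It follows that $g=fhg_1$, where $f:X_R\to\Z$ and $h$ is a permutation of $X_R$ with sign changes. By Lemma~\ref{lem:sort}, $|hg_1|\le CR\log R$. Therefore $\|f\|_2\le\ell_2(g)+CR\log R\le CN\log N$, and by H\"older's inequality
$$
\|f\|_q\le(3R)^{\frac1q-\frac12}\|f\|_2\le CN^{\frac1q+\frac12}\log N=CN^{2\beta}\log N .
$$
Lemma~\ref{lem:transl} finishes the proof.
\end{proof}

Lemmas~\ref{lem:range} and~\ref{lem:Ucomp} give $\alp(U_\beta)\ge\frac1{2\beta}$. To bound the speed from below we count visits.

\begin{lem}\label{lem:occ}
Let a group generated by $S$ act transitively on an infinite set $X\ni0$, and let $S_0\subseteq S$ be a nonempty set of generators that act trivially. Among the first $n$ steps of the simple random walk, let $L(x)$ be the number of steps in $S_0$ taken while token $x$ is at $0$. Then for large $n$, with probability at least $\frac12$,
$$
\sum_xL(x)^s\ge c\,n^{(1+s)/2}\qquad\text{for all }0<s\le1 .
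$$
\end{lem}

\begin{proof}
The same token is at $0$ at times $i\le j$ exactly when $W_i^{-1}W_j$ fixes $0$. The Schreier graph is infinite, connected and regular, so this has probability at most $C(1+j-i)^{-1/2}$ (see~\cite[\S14]{Woe}). Hence $\E\sum_xL(x)^2\le Cn^{3/2}$. So with probability at least $\frac12$ we have both $\sum_xL(x)\ge cn$ and $\sum_xL(x)^2\le Cn^{3/2}$. On this event, the tokens with $L(x)\le C'\sqrt n$ account for at least half of $\sum_xL(x)$. They contribute at least $\frac12cn\,(C'\sqrt n)^{s-1}$ to $\sum_xL(x)^s$.
\end{proof}

Consider the simple random walk on $U_\beta$ with the generators above. Condition on all its steps, except for the signs of the steps in $S_0=\{u,u^{-1}\}$. The coordinate of $PW_n-P$ carried by token $x$ is then a constant plus a sum of $L(x)$ independent random signs. Its expected absolute value is at least $c\sqrt{L(x)}$. By convexity of the norm and Lemma~\ref{lem:occ},
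$$
\E|W_n|\ge c\,\E\,\ell_q(W_n)\ge c\,\E\Big(\sum_xL(x)^{q/2}\Big)^{1/q}\ge c\,n^{\frac1{2q}+\frac14}=c\,n^\beta .
$$
The inequality $\alp\le\frac1{2\beta(G,\mu)}$ of Proposition~\ref{prop:ineq} now forces both $\alp(U_\beta)=\frac1{2\beta}$ and $\E|W_n|=n^{\beta+o(1)}$.

For larger exponents we follow~\cite{NP}. Suppose that $U_\beta$ has been constructed, and set $U_{(1+\beta)/2}=U_\beta\wr\Z$, the restricted wreath product with its standard generators. Theorem 1.2 of~\cite{NP} states that $\alp(G\wr\Z)\ge\frac{2\alp(G)}{2\alp(G)+1}$ whenever $\alp(G)\ge\frac12$. Here this gives $\alp\ge\frac1{1+\beta}$. Conditionally on the motion in $\Z$, the lamp $x$ performs $L(x)$ steps of the walk on $U_\beta$. So by Lemma~\ref{lem:occ},
$$
\E|W_n|\ge c_\e\,\E\sum_xL(x)^{\beta-\e}\ge c_\e\, n^{(1+\beta-\e)/2}
$$
for every small $\e>0$. Again Proposition~\ref{prop:ineq} turns both bounds into equalities of exponents. Iterating, we reach every $\beta<1$. For $\beta=1$ take $\Z\wr\Z^2$, which has $\alp=\frac12$ and speed $n^{1-o(1)}$ by~\cite{NP}. \qed

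\section{Proof of Proposition~\ref{prop:L}}\label{sec:L}

In this section $C$ and $c$ are absolute constants, and $C_p$, $c_p$ may also depend on $p$ and $\alpha$.

A {\bf marked group} is a group $\G$ generated by involutions $s_1,\dots,s_\kappa$, with $\kappa\in\{3,4\}$, such that sending the $s_i$ to the standard basis defines a homomorphism $\G\to(\Z/2)^\kappa$. Denote its kernel by $\G^\circ$. Each letter occurs an even number of times in any word for an element of $\G^\circ$. Let $\Sigma(\G)$ be the set of elements of $\G^\circ$ of length at most $9$. By Schreier rewriting, each $g\in\G^\circ$ is a product of at most $|g|$ elements of $\Sigma(\G)$. Let $F_\kappa$ be the free product of $\kappa$ copies of $\Z/2$. For $\omega\in F_\kappa$ we write $|\omega|_\G$ for the length of its image in $\G$.

\subsection*{The basic operation}

Fix $M\ge2$. Let $X=\Z/64M$, and write $|x|$ for the distance from $x$ to $0$ in this cycle. The reflections $y:x\mapsto-x$ and $z:x\mapsto1-x$ generate a dihedral group $D$, and $t=yz$ is the rotation $x\mapsto x+1$. Put $o_i=2^iM$ for $1\le i\le\kappa$. For a marked group $\G$, let $a\in\G^X$ equal $s_i$ at $o_i$ and $e$ elsewhere, and define
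$$
W_M(\G)=\langle y,z,a\rangle\le\G\wr_XD .
$$
This is a marked group with three generators. Indeed, the parities of $y$ and $z$ can be read from $D$, and the parity of $a$ is that of the total number of letters $s_1$ received by the tokens.

The range of a word in $y,z,a$ is measured in $D_\infty=\langle y,z\rangle$. We call the image in $D_\infty$ of a prefix of the word the {\bf cursor}. The value of the word in the lamplighter group $\Lambda=(\Z/2)\wr D_\infty$ records the final cursor, together with the parity of the number of letters $a$ read at each cursor position. For $\varphi\in\G^X$ put $\|\varphi\|=\max_x|\varphi(x)|$.

\begin{lem}\label{lem:metric}
Let $W=W_M(\G)$.
\begin{enumerate}
\item[(a)] Every $\varphi\in(\G^\circ)^X$ belongs to $W^\circ$. It is represented by a word of length at most $CM\|\varphi\|$ and range at most $CM$ that is trivial in $\Lambda$.
\item[(b)] Every $g=(\varphi,\sigma)\in W$ satisfies $2M(\|\varphi\|-1)\le|g|\le CM(1+\|\varphi\|)$.
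\item[(c)] For a word of range less than $M$ we have $\|\varphi\|\le1$, and its value in $W$ is determined by its value in $\Lambda$.
\item[(d)] A word that is trivial in $\Lambda$ represents an element of $(\G^\circ)^X$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Splitting $X$ into $64$ arcs, we may assume that $\varphi$ is supported on an arc $I\subseteq[0,64M)$ of $M$ points. For $Y\subseteq I$, the element
$$
A_i(Y)=\prod_{x\in Y}t^{o_i-x}at^{x-o_i}
$$
has a word of length at most $CM$. For each $j$, it applies $s_j$ to the tokens of $Y+o_j-o_i$. The arcs $I+o_j-o_i$ with $i\ne j$ are disjoint from each other and from $I$. Choose a geodesic word $\omega_x$ for each $\varphi(x)$, and let $Y_{n,i}$ be the set of $x\in I$ for which the $n$th letter of $\omega_x$ is $s_i$. The product $\prod_{n\le\|\varphi\|}\prod_iA_i(Y_{n,i})$ applies $\omega_x$ to each $x\in I$. For $j\neq i$, the token $x+o_j-o_i$ receives only $s_j$, once for each occurrence of $s_i$ in $\omega_x$. This happens an even number of times. For the same reason the word is trivial in $\Lambda$.

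(b) and (c). The letters $y$ and $z$ change $|x|$ by at most $1$. So if a token is at $o_i$ and at $o_j\neq o_i$ for two positions of the cursor, these positions are at least $2M$ apart. The letters received by token $x$ change at least $|\varphi(x)|-1$ times, which gives the lower bound in (b). While the cursor stays in the open ball of radius $M$, each token can reach at most one $o_i$, which gives (c).

For the upper bound in (b), take any word for $g$. Sweep once through $D$, reading $a$ at those positions of $D$ where the word read it an odd number of times, and then go to $\sigma$. This gives $g_1=(\varphi_1,\sigma)$ with $|g_1|\le CM$ and $\|\varphi_1\|\le2\kappa$. Moreover $gg_1^{-1}=\varphi\varphi_1^{-1}\in(\G^\circ)^X$, so (a) applies.

(d) Each token receives each $s_i$ an even number of times.
\end{proof}

The next lemma says that Hilbert space cannot keep the individual coordinates of an $\ell_\infty$ product long. Let $\G$ be a finite marked group. We say that a random element $\zeta$ of $\G^\circ$ has {\bf Hilbert size at most $h$} if
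$$
\E\big[\ell(\zeta)^2\big]\le h^2\max_{\Sigma(\G)}\ell^2
$$
for every Hilbert length $\ell$ on $\G^\circ$. Let $\zeta^X\in(\G^\circ)^X$ equal $\zeta$ at an independent uniformly random site, and $e$ elsewhere.

\begin{lem}\label{lem:cotype}
If $\zeta$ has Hilbert size at most $h$, then every Hilbert length $\ell$ on $(\G^\circ)^X$ satisfies
$$
\E\big[\ell(\zeta^X)^2\big]\le C\Big(1+\frac{h^2}{|X|}\Big)\max_{\Sigma(\G)^X}\ell^2 .
$$
\end{lem}

\begin{proof}
A finite group has a fixed point, so $\ell(g)=\|vg-v\|$ for some orthogonal representation and some vector $v$. Let $\nu$ be the average of $\delta_e$ and the uniform measure on $\Sigma=\Sigma(\G)$. Write $\gamma_x$ for the element $\gamma$ placed at the site $x$, and put $A_x\xi=\xi-\sum_\gamma\nu(\gamma)\,\xi\gamma_x$. The operators $A_x$ are self-adjoint, commute, and have spectrum in $[0,1]$. Since $|\Sigma|\le C$, every vector $\xi$ satisfies $\max_{\gamma\in\Sigma}\|\xi\gamma_x-\xi\|^2\le C\langle A_x\xi,\xi\rangle$. Therefore
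$$
\E\|\xi\zeta^X-\xi\|^2\le\frac{Ch^2}{|X|}\langle A\xi,\xi\rangle,\qquad\text{where }A=\sum_xA_x .
$$
Split $v=v_1+v_2$ according to the parts $[0,1]$ and $(1,\infty)$ of the spectrum of $A$. Then
$$
\E\big[\ell(\zeta^X)^2\big]\le2\,\E\|v_1\zeta^X-v_1\|^2+8\|v_2\|^2\le C\Big(1+\frac{h^2}{|X|}\Big)\big\langle\min\{A,1\}v,v\big\rangle .
$$
For numbers $\lambda_x\in[0,1]$ we have $\min\{\sum\lambda_x,1\}\le2\big(1-\prod(1-\lambda_x)\big)$. So the last inner product is at most $2\langle v-\prod_x(1-A_x)v,v\rangle$. This equals $\E[\ell(\varphi)^2]$, where $\varphi\in\Sigma^X$ has law $\nu^{\otimes X}$.
\end{proof}

By Lemma~\ref{lem:metric}(a), the elements of $\Sigma(\G)^X$ have length at most $CM$ in $W_M(\G)$. Together with Lemmas~\ref{lem:metric}(b) and~\ref{lem:cotype}, this shows that if $\zeta$ has Hilbert size at most $h$ and $|\zeta|\ge2$, then in $W_M(\G)$
\begin{equation}\label{eq:step}
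|\zeta^X|\ge M|\zeta|,\qquad\text{and $\zeta^X$ has Hilbert size at most }C\sqrt{M^2+Mh^2}.
\end{equation}
So one application of $W_M$ multiplies the word length by $M$ and, once $h^2\ge M$, the Hilbert size by only $C\sqrt M$.

In $L_p$ the corresponding loss is only a power $M^{O(1/p)}$, and this will control the speed. Fix $p\ge2$ and a number $l\ge1$, and put
$$
\Phi_m(\tau)=\tau+\min\{\tau^2/m,\ ml\}.
$$
Then $M\Phi_m(\tau/M)=\Phi_{mM}(\tau)$, and $\Phi_m(\lambda\tau)\le\lambda^2\Phi_m(\tau)$ for $\lambda\ge1$. For $K\ge1$, call $\G$ {\bf $(K,m)$-controlled} if there is a normalized $p$-length $\ell$ on $F_\kappa$ such that $|\omega|_\G\le K\Phi_m(\ell(\omega))$ for all $\omega\in F_\kappa$. By Lemma~\ref{lem:range} there is a normalized Hilbert length $\psi$ on $F_3=\langle y,z,a\rangle$ with
\begin{equation}\label{eq:psi}
\psi(\omega)\ge c_p(1+\rho(\omega))^{1-1/p}\qquad(\omega\ne e).
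\end{equation}

\begin{lem}\label{lem:control}
Let $\G$ be $(K,m)$-controlled, and write $(\varphi_\omega,\sigma_\omega)$ for the image of $\omega\in F_3$ in $W_M(\G)$. There is a normalized $p$-length $\ell'$ on $F_3$ such that
\begin{equation}\label{eq:control}
M\|\varphi_\omega\|\le CKM^{2/p}\,\Phi_{mM}\big(\ell'(\omega)+M\big).
\end{equation}
Moreover, $W_M(\G)$ is $(K',mM)$-controlled with $K'=C_p\max\{M,M^{4/p}K\}$.
\end{lem}

\begin{proof}
Write $\ell(\omega)=\|v\omega-v\|$, with $F_\kappa$ acting on a space $B$. The midpoint $v_i=\frac12(v+vs_i)$ is fixed by $s_i$ and lies within $\frac12$ of $v$. Let $P:X\to B$ be the piecewise linear function of $|x|$ with $P(o_i)=v_i$ that is constant for $|x|\le o_1$ and for $|x|\ge o_\kappa$. The group $F_3$ acts on $\ell_p(X;B)$ through $W_M(F_\kappa)$. The letters $a$ and $y$ fix $P$, and $\|Pz-P\|\le|X|^{1/p}/M$. Hence $\ell'(\omega)=M|X|^{-1/p}\|P\omega-P\|$ is a normalized $p$-length.

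Let $\omega_x\in F_\kappa$ be the element received by token $x$. The coordinate of $P\omega-P$ at $x\sigma_\omega$ is $P(x)\omega_x-P(x\sigma_\omega)$. All values of $P$ lie within $\frac12$ of $v$, so this coordinate has norm at least $\ell(\omega_x)-1$. Thus $\ell(\omega_x)\le8M^{1/p}(\ell'(\omega)+M)/M$, and~\eqref{eq:control} follows from the two properties of $\Phi$.

Now let $\ell''=(\frac12\ell'^{\,p}+\frac12\psi^p)^{1/p}$ and $\omega\ne e$. If $\rho(\omega)<M$, then parts (b) and (c) of Lemma~\ref{lem:metric} give $|\omega|_{W_M(\G)}\le CM\le C_pM\,\Phi_{mM}(\ell''(\omega))$. If $\rho(\omega)\ge M$, then~\eqref{eq:psi} gives $\ell'(\omega)+M\le C_pM^{1/p}\ell''(\omega)$. In this case Lemma~\ref{lem:metric}(b) and~\eqref{eq:control} yield $|\omega|_{W_M(\G)}\le C_pKM^{4/p}\Phi_{mM}(\ell''(\omega))$.
\end{proof}

\subsection*{Towers over expanders}

The group $GL_3(\Z)$ is generated by four involutions $g_1,\dots,g_4$: two transposition matrices, the matrix $\mathrm{diag}(-1,1,1)$, and the product of the latter with the elementary matrix $e_{12}(1)$. Pairing the $g_i$ with the standard basis of $(\Z/2)^4$ gives a marked group $\widetilde E\le GL_3(\Z)\times(\Z/2)^4$. Both $\widetilde E$ and $\widetilde E^\circ$ have property (T), see~\cite{BHV}. The reductions $E$ of $\widetilde E$ modulo $2^N$ are therefore expanders, and their diameters are comparable to $N$. By property (T) for $\widetilde E^\circ$, every element of $E^\circ$ has Hilbert size at most $C$.

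Take such an $E$ with diameter $l\ge8$, and choose $\zeta_0\in E^\circ$ with $|\zeta_0|\ge l-4\ge l/2$. The Cayley graph of $F_4$ is a tree, so the square root of its word length is a Hilbert length. Hence $E$ is $(1,1)$-controlled.

Let $\G$ be obtained from $E$ by applying $W_M$ a total of $L$ times, and put $m=M^L$. Induction, using Lemma~\ref{lem:metric}(b), \eqref{eq:step} and Lemma~\ref{lem:control} respectively, gives three facts.
\begin{enumerate}
\item[(T1)] $\diam\G\le C^Lml$.
\item[(T2)] There is a random $\zeta\in\G^\circ$, always of length at least $ml/2$, whose Hilbert size is at most $(CM)^{(L+1)/2}$.
\item[(T3)] For every $p\ge2$, the group $\G$ is $(K,m)$-controlled with $K=MC_p^Lm^{4/p}$.
\end{enumerate}

We now choose the parameters. For $\alpha>0$ put
$$
A=\min\Big\{1,\frac1\alpha-1\Big\},\qquad B=\max\Big\{0,\frac1\alpha-2\Big\},\qquad b=\max\Big\{\frac12,\frac1{1+2\alpha}\Big\}.
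$$
Checking the cases $\alpha\ge\frac12$ and $\alpha<\frac12$ separately, one finds
\begin{equation}\label{eq:exponents}
1+A+B=\frac1\alpha,\qquad(1+A)(1-2b)+B(1-b)=0 .
\end{equation}
For a large integer $M_j$, set $k_j=M_j^{M_j}$ and $L_j=\lfloor AM_j\rfloor$, and choose $E_j$ with diameter $l_j$ comparable to $k_j^B$. If $\alpha=0$, use $A=1$ and $B=j$ instead. Let $\G_j$ be the tower with these parameters, and let $m_j=M_j^{L_j}$. As $j\to\infty$,
\begin{equation}\label{eq:params}
m_j\le k_j,\qquad m_j=k_j^{A+o(1)},\qquad M_jC_p^{L_j}=k_j^{o(1)}\ \text{ for each fixed }p.
\end{equation}
We take $M_1$ large and let $M_j$ grow so quickly that $k_{j+1}\ge(k_j\diam\G_j)^3$. Define $\Delta=\Delta_\alpha$ to be the subgroup of
$$
\Lambda\times\prod_{j\ge1}W_{k_j}(\G_j)
$$
generated by the diagonal elements $y,z,a$. Write $X_j=\Z/64k_j$. By Lemma~\ref{lem:metric}(c), the kernel of $\Delta\to\Lambda$ lies in the direct sum of the finite groups $W_{k_j}(\G_j)$. So $\Delta$ is elementary amenable.

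\begin{lem}\label{lem:Delta}
\begin{enumerate}
\item[(a)] Every $\varphi\in(\G_J^\circ)^{X_J}$, extended trivially to the other factors, lies in $\Delta$, and it has length at most $Ck_J(1+\|\varphi\|)$.
\item[(b)] Let $\omega$ be a word of range at most $r$, where $r\ge1$. Let $J$ be the largest index with $k_J\le r$, and let $(\varphi,\sigma)$ be the value of $\omega$ in the $J$th factor. Then
$$
|\omega|_\Delta\le C\big(r+k_J\|\varphi\|\big).
$$
If there is no such $J$, the second term is omitted.
\end{enumerate}
\end{lem}

\begin{proof}
Put $N_J=\prod_{j\le J}(\G_j^\circ)^{X_j}$, and take an element of $N_J$ with $J$th component $\varphi$. The word for $\varphi$ from Lemma~\ref{lem:metric}(a) is trivial in $\Lambda$ and has range at most $Ck_J<k_{J+1}$. By parts (c) and (d) of that lemma it represents an element of $N_J$, and this differs from the given element by an element of $N_{J-1}$. By induction, $N_J\subseteq\Delta$ and the given element has length at most
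\begin{equation}\label{eq:NJ}
Ck_J\|\varphi\|+C\sum_{j<J}k_j\diam\G_j\le Ck_J(1+\|\varphi\|).
\end{equation}
This proves (a).

For (b), sweep through the ball of radius $r$ in $D_\infty$ to get a word $\omega_1$ with the same value in $\Lambda$ as $\omega$. We can arrange that it has length at most $Cr$ and range at most $r$, and reads $a$ at most once at each cursor position. In the $J$th factor, each token then receives at most $Cr/k_J$ letters from $\omega_1$. By Lemma~\ref{lem:metric}(c),(d), the word $\omega\omega_1^{-1}$ represents an element of $N_J$. Its $J$th component $\varphi'$ satisfies $\|\varphi'\|\le\|\varphi\|+Cr/k_J$. Now apply~\eqref{eq:NJ}.
\end{proof}

\subsection*{The compression and the speed of $\Delta$}

\emph{The bound $\alp(\Delta)\ge\alpha$.} We may assume $\alpha>0$. By (T1), \eqref{eq:exponents} and~\eqref{eq:params}, we have $k_j\diam\G_j\le k_j^{1/\alpha+o(1)}$. So Lemma~\ref{lem:Delta}(b) gives $|g|\le C_\e(1+\rho(g))^{1/\alpha+\e}$ for all $g\in\Delta$ and $\e>0$. The claim follows from Lemma~\ref{lem:range}.

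\medskip\noindent\emph{The bound $\alp(\Delta)\le\alpha$.} Let $\ell$ be a normalized Hilbert length on $\Delta$, and restrict it to the subgroup $(\G_j^\circ)^{X_j}$. By Lemma~\ref{lem:Delta}(a), it is at most $Ck_j$ on $\Sigma(\G_j)^{X_j}$. Apply Lemma~\ref{lem:cotype} to the element $\zeta$ from (T2). Some value $g_j$ of $\zeta^{X_j}$ then satisfies
$$
\ell(g_j)^2\le C\big(k_j^2+k_j(CM_j)^{L_j+1}\big)\le k_j^{2+o(1)}.
$$
On the other hand, Lemma~\ref{lem:metric}(b) gives $|g_j|\ge k_jm_jl_j/2$. This is $k_j^{1/\alpha+o(1)}$ if $\alpha>0$, and at least $k_j^{\,j}$ for large $j$ if $\alpha=0$. Since $\Delta$ is amenable, $\alp(\Delta)\le\alpha$.

\medskip\noindent\emph{The speed.} There is nothing to prove if $\alpha=0$, so assume $b<1$. Fix $p\ge2$. Let $\ell_j'$ be the $p$-length on $F_3$ given by Lemma~\ref{lem:control} for $W_{k_j}(\G_j)$, and put
$$
\ell=\Big(\psi^p+\sum_jj^{-2}\,\ell_j'^{\,p}\Big)^{1/p}.
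$$
Let $\omega\in F_3$, $\tau=1+\ell(\omega)$ and $r=1+\rho(\omega)$, and take $J$ and $\varphi$ as in Lemma~\ref{lem:Delta}(b). We drop the index $J$ from $k$, $m$ and $l$. By~\eqref{eq:psi},
$$
J\le k\le r\le C_p\tau^{p/(p-1)},\qquad\text{and hence}\qquad T:=\ell_J'(\omega)+k\le J^{2/p}\tau+k\le C_p\tau^{1+4/p}.
$$
Bounding a minimum by a weighted geometric mean, and using~\eqref{eq:exponents} and~\eqref{eq:params}, we get
$$
\Phi_{mk}(T)\le T+\Big(\frac{T^2}{mk}\Big)^{b}(mkl)^{1-b}=T+T^{2b}(mk)^{1-2b}l^{1-b}\le C_p\,k^{1/p}\,T^{2b}.
$$
By (T3) and~\eqref{eq:params}, the constant $K$ of $\G_J$ is at most $C_pk^{5/p}$. So Lemma~\ref{lem:Delta}(b) and~\eqref{eq:control} give
$$
|\omega|_\Delta\le C_p\big(r+k^{8/p}T^{2b}\big)\le C_p\,\tau^{2b+C/p}.
$$
For large $p$ the exponent is at most $2$, and Lemma~\ref{lem:speed} yields $\beta(\Delta,\mu)\le b+C/p$ for every step distribution $\mu$. Letting $p\to\infty$ completes the proof of Proposition~\ref{prop:L}, and with it the proof of Theorem~\ref{thm:main}. \qed

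\begin{remark}\label{rem:liminf}
Naor and Peres~\cite{NP} work with $\beta^*(G)$, the supremum over generating sets of $\liminf\log\E|W_n|/\log n$. For this parameter, the pairs that occur among infinite amenable groups are exactly those with
$$
\tfrac12\le\beta^*\le1\qquad\text{and}\qquad0\le\alp\le\tfrac1{2\beta^*}.
$$
These conditions are necessary by~\cite{LP,NP}. For sufficiency, consider any step distribution on $\Delta_\alpha$, lifted to $F_3$, at the times $n_j=(k_j\diam\G_j)^2$. For large $j$, the range is then less than $k_{j+1}-1$. So Lemma~\ref{lem:Delta}(b) gives $|W_{n_j}|_\Delta\le C(\rho(W_{n_j})+\sqrt{n_j})$. By Lemma~\ref{lem:range} and~\eqref{eq:NP}, the expectation of this is at most $n_j^{1/2+o(1)}$. Hence $U_\beta\times\Delta_\alpha$ has $\beta^*=\beta$ and $\alp=\alpha$ for every $\alpha\le\frac1{2\beta}$. \fin
\end{remark}

\begin{remark}
The groups $U_\beta$ also have compression exponent exactly $\frac1{2\beta}$ in $L_p$ for every $2\le p<\infty$. The lower bound holds because $L_p$ contains $L_2$. The upper bound is the Markov type argument of~\cite{ANP}, in the form recorded in~\cite{NP}. So that argument is sharp in all of these spaces, at every speed exponent. We have not determined the analogue of the lower boundary in~\eqref{eq:region} for $p\ne2$. \fin
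\end{remark}

\begin{remark}
A group has Shalom's property $H_{\mathrm{FD}}$~\cite{Sha} if each of its unitary representations with nonzero reduced first cohomology has a nonzero finite dimensional subrepresentation. De Cornulier, Tessera and Valette~\cite{CTV} conjectured that a finitely generated group with a bi-Lipschitz embedding into Hilbert space is virtually abelian, and they proved this for groups with $H_{\mathrm{FD}}$. We do not settle their conjecture. However, $U_{1/2}$ shows that compression exponents cannot detect $H_{\mathrm{FD}}$: it is amenable and has $\alp=1$, yet it fails this property. Indeed, the cocycle defined by $P$ in Section~\ref{sec:U} satisfies $\ell_2(u^n)=n$, so it is not a limit of coboundaries. Its linear part acts on $\ell_2(X)$ by signed permutations, transitively on $X$. An invariant projection of finite rank therefore has constant diagonal, and so it vanishes. \fin
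\end{remark}

\end{document}
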